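\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Sy}{\mathfrak{S}}
\newcommand{\nV}[1]{\|#1\|_{V}}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Definition}{Definition}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\allowdisplaybreaks

\begin{document}
\title{On the critical speed for weak uniqueness through collisions of a rigid body in a 2D viscous fluid with Navier slip conditions}
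\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a rigid body in a 2D viscous incompressible fluid with Navier slip conditions, Bravin proved in \cite{Br} that weak solutions are unique and satisfy the energy equality until the body touches the wall. In this paper we go through the collision. We show that collisions with non-zero speed occur for open sets of data, without force or symmetry, and we classify all the weak solutions in which the body rebounds from a non-degenerate contact. The solution with energy equality is unique beyond the collision if and only if the impact speed is at most $4(\kappa+2\alpha)$, where $\kappa$ is the relative curvature at the contact point, $\alpha$ is the friction coefficient and the viscosity is $1$. Above this speed such solutions form exactly a one-parameter family, indexed by the strength of a jet which appears spontaneously in the opening gap.
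\end{abstract}

\section*{Introduction}

The Cauchy problem for a rigid body in a viscous incompressible fluid is well understood as long as the body stays away from the wall. In 2D weak solutions are then unique, by \cite{GS} for no-slip conditions and by \cite{Br} for Navier slip conditions. With no-slip conditions a disk cannot reach a flat wall in finite time \cite{H}, and a main reason for introducing slip is to remove this paradox. For the slip model, weak solutions up to collision were constructed in \cite{GVH}. Contact in finite time was proved in \cite{GVHW} for a ball falling in a symmetric configuration; see also \cite{W} and \cite{HT} in 2D, and \cite{TW} for an elastic wall. It is therefore natural to ask whether the model determines the motion after a collision.

Little is known about this question. Weak solutions which allow for contacts were constructed in \cite{SMST} for no-slip conditions, and in \cite{CN} when the fluid slips on the body only. In \cite{NP} the fluid equations with slip are solved around a ball which strikes a wall along a prescribed trajectory. The closest earlier result is the no-slip example of Starovoitov \cite{St}, in which a suitable external force produces two solutions: the body stays on the wall in one of them and leaves it in the other. Such an example suggests that the only thing missing is an impact law.

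In this paper we prove that for the slip model an impact law is enough below an explicit critical speed, and is not enough above it. We first solve the Cauchy problem for a body which leaves the wall with speed $v>0$, see Theorem \ref{THE:off}. There is exactly one solution if $v\leq 4(\kappa+2\alpha)$, and exactly a line of solutions otherwise. All of them are continuous in $L^2$ and satisfy the energy equality, and no force is applied. We then show that collisions with non-zero speed occur for open sets of data, see Theorem \ref{THE:col}, and we classify the weak solutions after such a collision, see Theorem \ref{THE:reb}.

Let us explain the mechanism. When the body leaves the wall, a new loop appears in the fluid domain. If $h$ is the width of the gap, the circulation $\Gamma$ along this loop satisfies, at leading order,
\[
\Gamma'=-\frac{\kappa+2\alpha}{h}\,\Gamma .
\]
For $h\simeq vt$ this gives $\Gamma\simeq At^{-\gamma}$ with $\gamma=(\kappa+2\alpha)/v$. The corresponding flow is a jet through the gap, with energy of order $h^{1/2}\Gamma^2$ and dissipation rate of order $h^{-1/2}\Gamma^2$. When $\gamma<1/4$ the jet starts with zero energy and has finite total dissipation, so the initial datum does not see $A$. The main work is to prove, for the full nonlinear system, that every $A$ occurs and that there is no other source of non-uniqueness.

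Several ideas come from earlier work. Non-uniqueness through an unstable mode of a self-similar flow is the scenario proposed by Jia and \v{S}ver\'ak \cite{JS} for 3D Leray solutions, and realised in \cite{ABC} with a force and in \cite{HWY} with computer assistance. Here the self-similar flow is the one in the gap, and the exponent is explicit. The fact that circulation can be created when a contact is broken was used by Lighthill \cite{L} in the study of insect flight. We also use explicit fields in the gap as in \cite{H,GVHW}, the classical decomposition of the velocity for a body in a perfect fluid, see for instance \cite{GMS}, and a change of variables to compare two solutions as in \cite{GS,Br}.

\section{Setting}

\subsection{The system}

Let $\Omega\subset\R^2$ be a smooth, bounded, simply connected domain. The body is the closure of another such domain, and has mass $m>0$ and moment of inertia $\mathcal J>0$. Its position is $q=(x_G,\theta)$, where $x_G$ is the center of mass and $\theta$ the angle. It then occupies a set $\cS_q\subset\overline\Omega$, and the fluid occupies $\cF_q=\Omega\setminus\cS_q$. We write $\cS$ and $\cF$ when the position is clear. With $(\ell,r)=q'$ and $x^\perp=(-x_2,x_1)$, the velocity of the body is $u_S=\ell+r(x-x_G)^\perp$. \emph{On $\partial\Omega$ we use the convention $u_S=0$.} The equations are
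\begin{gather*}
\partial_tu+u\cdot\nabla u+\nabla p=\Delta u,\qquad \div u=0\qquad\text{in }\cF,\\
(u-u_S)\cdot n=0,\qquad (D(u)n)\cdot\tau=-\alpha(u-u_S)\cdot\tau\qquad\text{on }\partial\cF,\\
m\ell'=-\int_{\partial\cS}\Sigma n,\qquad \mathcal Jr'=-\int_{\partial\cS}(x-x_G)^\perp\cdot\Sigma n .
\end{gather*}
Here $D(u)$ is the symmetric gradient, $\Sigma=2D(u)-p\Id$, $n$ is the outer normal to $\cF$, $\tau$ is a unit tangent and $\alpha\geq0$. This is the system of \cite{Br}.

\subsection{Definition of weak solutions}

Let $\cH_q$ be the space of fields $u=\nabla^\perp\psi$, $\psi\in H^1_0(\Omega)$, which coincide in $\cS_q$ with a rigid field $u_S=\ell_u+r_u(x-x_G)^\perp$. We set
\begin{gather*}
\langle u,\varphi\rangle=\int_{\cF}u\cdot\varphi+m\,\ell_u\cdot\ell_\varphi+\mathcal Jr_ur_\varphi,\qquad E(u)=\tfrac12\langle u,u\rangle,\\
\nV{u}=\|u\|_{H^1(\cF)}+|\ell_u|+|r_u|,\\
\cD(u,\varphi)=2\int_\cF D(u):D(\varphi)+2\alpha\int_{\partial\cF}(u-u_S)\cdot(\varphi-\varphi_S).
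\end{gather*}
Traces are taken from the fluid side.

\begin{Definition}\label{def:weak}
A weak solution on an open time interval is a pair $(q,u)$ such that $q$ is locally Lipschitz, $u(t)\in\cH_{q(t)}$, $q'=(\ell_u,r_u)$, $u\in L^\infty_{loc}(L^2(\Omega))$, $\nV u\in L^2_{loc}$, and
\begin{equation}\label{weak}
\frac{d}{dt}\langle u,\varphi\rangle=\int_{\cF}u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)+m\,\ell_u\cdot\ell_\varphi'+\mathcal Jr_ur_\varphi'-\cD(u,\varphi)
\end{equation}
in the sense of distributions for every test function $\varphi$. A test function is a field $\varphi\in C^0(L^2(\Omega))$ such that $\varphi(t)\in\cH_{q(t)}$, $(\ell_\varphi,r_\varphi)$ is locally Lipschitz, $\nV\varphi\in L^\infty_{loc}$ and $\|\partial_t\varphi\|_{L^2(\cF)}\in L^1_{loc}$, the derivative being taken inside the fluid region. The solution is contact-free if $\cS_{q(t)}\subset\Omega$ for all $t$.
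\end{Definition}

The test functions include those of \cite{GVH,Br}. As in \cite{HT}, the $H^1$ norm is taken in the fluid domain only. For contact-free solutions the definition is equivalent to that of \cite{Br}, as one sees by fixing the domain and regularizing $\varphi$. For the contacts considered below, Lemma \ref{lem:lift} shows that all the terms of \eqref{weak} are integrable.

\subsection{The known result before collision}

\begin{Theorem}[\cite{GVH}; Theorems 1, 2 and 3 of \cite{Br}]\label{THE:known}
Let $\cS_{q_0}\subset\Omega$ and $u_0\in\cH_{q_0}$. There is a contact-free weak solution on an interval $(0,T)$ with $q(0)=q_0$, $u\in C^0([0,T);L^2(\Omega))$ and $u(0)=u_0$, such that either $T=\infty$ or $\dist(\cS_{q(t)},\partial\Omega)\to0$ as $t\to T$. Every contact-free weak solution is continuous with values in $L^2(\Omega)$, is determined for $t\geq s$ by its value at time $s$, and satisfies
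\begin{equation}\label{energy}
E(u(t))+\int_s^t\cD(u,u)=E(u(s)).
\end{equation}
\end{Theorem}

\subsection{Simple contacts}

A position $q_*$ is a \emph{simple contact} if $\partial\cS_{q_*}$ and $\partial\Omega$ meet at exactly one point and have different curvatures there. For $q$ close to $q_*$ there is a unique pair of points close to the contact point, one on each curve, with a common normal line. We use direct orthonormal coordinates, depending smoothly on $q$, in which these points are $(0,0)\in\partial\Omega$ and $(0,h)\in\partial\cS_q$, with $h=h(q)\geq0$. Near the origin the wall and the body are graphs $x_2=g^-(x_1)$ and $x_2=g^+(x_1)$, and
\[
H(x_1):=g^+(x_1)-g^-(x_1)=h+\tfrac12\kappa_qx_1^2+O(|x_1|^3).
\]
We call $\kappa=\kappa_{q_*}>0$ the relative curvature. For $u=\nabla^\perp\psi\in\cH_q$ we define the \emph{normal velocity} and the \emph{flux through the gap} by
\[
\nu(u)=u_{S,2}(0,h),\qquad Q(u)=\psi(0,h).
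\]
Along a weak solution we have $h'=\nu(u)$.

\section{Main results}

Given a simple contact $q_*$, we define the critical speed
\[
v_c=4(\kappa+2\alpha).
\]
Let $u_*\in\cH_{q_*}$. A \emph{solution issued from} $(q_*,u_*)$ is a contact-free weak solution on some interval $(0,T)$ such that $q(t)\to q_*$ and $u(t)\to u_*$ in $L^2(\Omega)$ as $t\to0$. It satisfies \eqref{energy} with $s=0$. We identify two solutions which agree for small $t$; by Theorem \ref{THE:known} they agree until the next contact.

\begin{Theorem}\label{THE:off}
Let $q_*$ be a simple contact and let $u_*\in\cH_{q_*}$ satisfy $v:=\nu(u_*)>0$. Set $\gamma=(\kappa+2\alpha)/v$.
\begin{enumerate}
\item If $v\leq v_c$, there is exactly one solution issued from $(q_*,u_*)$.
\item If $v>v_c$, then for every $a\in\R$ there is exactly one solution issued from $(q_*,u_*)$ such that
\[
\lim_{t\to0}t^{\gamma-\frac12}\,Q(u(t))=a,
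\]
and there are no other solutions issued from $(q_*,u_*)$.
\end{enumerate}
\end{Theorem}

For a fluid with kinematic viscosity $\nu_0$ and slip length $L_s=1/(2\alpha)$, a rescaling of time gives $v_c=4\nu_0(\kappa+1/L_s)$. The threshold does not depend on the mass of the body, on the geometry away from the contact point, or on the rest of $u_*$. If the data are symmetric with respect to the common normal, the solutions with $a\neq0$ break this symmetry.

The second result shows that simple contacts are reached with non-zero speed.

\begin{Theorem}\label{THE:col}
Let $q_*$ be a simple contact and let $v,E_0>0$. If $q_0$ is close enough to $q_*$, $h(q_0)>0$, and $u_0\in\cH_{q_0}$ satisfies $E(u_0)\leq E_0$ and $\nu(u_0)\leq-2v$, then the solution of Theorem \ref{THE:known} reaches a simple contact at a time $t_*\leq h(q_0)/v$. Moreover $\lim_{t\uparrow t_*}h'(t)$ exists and is at most $-v$.
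\end{Theorem}

Consider now any solution given by Theorem \ref{THE:known} which reaches a simple contact $q_*$ at a time $t_*$, with $h'(t)\to-v<0$. A \emph{continuation} is a weak solution on some $(0,T)$, $T>t_*$, which agrees with it before $t_*$ and satisfies the energy inequality
\begin{equation}\label{ineq}
E(u(t))+\int_0^t\cD(u,u)\leq E(u_0)\qquad\text{for a.e. }t.
\end{equation}
Nothing is assumed on its set of contact times. Again we identify continuations which agree near $t_*$. Let $N\in\cH_{q_*}$ be defined by $\langle N,\varphi\rangle=\nu(\varphi)$ for all $\varphi\in\cH_{q_*}$, and let $m_*=1/\langle N,N\rangle$.

\begin{Theorem}\label{THE:reb}
In this situation $u(t)$ converges in $L^2(\Omega)$, as $t\uparrow t_*$, to some $u^-\in\cH_{q_*}$. Set $u^e=u^-+(1+e)m_*vN$.
\begin{enumerate}
\item Every continuation has a restitution coefficient: there is $e\in[0,1]$ such that $h'(t)$ has the essential limit $ev$ as $t\downarrow t_*$.
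\item For each $e\in(0,1]$, the continuations with coefficient $e$ are exactly the solutions issued at time $t_*$ from $(q_*,u^e)$. Hence there is one if $ev\leq v_c$, and a family indexed by $a\in\R$ if $ev>v_c$.
\item Equality holds in \eqref{ineq} near $t_*$ if and only if $e=1$.
\end{enumerate}
\end{Theorem}

\begin{Corollary}
Beyond such a collision, weak solutions with the energy inequality are never unique. Weak solutions with the energy equality exist, and they are unique if and only if $v\leq v_c$. If the body admits a simple contact, both $v<v_c$ and $v>v_c$ occur for open sets of initial data, which contain smooth data.
\end{Corollary}

We do not classify the continuations with $e=0$, and we do not consider multiple or degenerate contacts.

\section{Introduction to the proof of Theorem \ref{THE:off}}

We fix a simple contact $q_*$, a small $d_0>0$, and then a small neighbourhood $\cU$ of $q_*$ in the set of positions. The constants in $\lesssim$, $\approx$ and $O(\cdot)$ are uniform for $q\in\cU$. We denote by $\|\cdot\|$, $\|\cdot\|_4$, $\|\cdot\|_1$ and $\|\cdot\|_\partial$ the norms of $L^2(\cF)$, $L^4(\cF)$, $H^1(\cF)$ and $L^2(\partial\cF)$. A rigid field is described by its coordinates $\xi\in\R^3$ in the frame of the body. Its normal velocity is $\nu_q\cdot\xi$, where $\nu_q\in\R^3\setminus\{0\}$ is smooth in $q$.

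\subsection{The gap}

Let $\cG=\{|x_1|<d_0,\ g^-<x_2<g^+\}$ and
\[
\rho(x)=h+|x|^2 .
\]
In $\cG$ we have $\rho\approx H\approx h+x_1^2$. Outside $\cG$ we have $\rho\approx1$, and the geometry does not degenerate. Thus
\begin{equation}\label{int}
\int_\cF\rho^{-1}\lesssim1,\qquad \int_\cF\rho^{-1-s}+\int_{\partial\cF}\rho^{-s}\lesssim h^{\frac12-s}\quad\text{for }s>\tfrac12 .
\end{equation}
For a small fixed $c$, the ball $B(x,c\rho(x))$ meets at most one of the two boundary curves. After rescaling by $\rho(x)$, the local Sobolev, trace and Schauder estimates therefore hold with uniform constants. We can cover $\cF$ by such balls with bounded overlap.

Let $k$ be the curvature of $\partial\cF$, defined by $\partial_\tau n=k\tau$. Its values at $(0,0)$ and $(0,h)$ add up to $-\kappa_q$. Let $h>0$ and let $u,\varphi\in\cH_q$ have finite $V$ norm, with $\varphi_S=0$. Then
\begin{equation}\label{Dform}
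\cD(u,\varphi)=\int_\cF\curl u\,\curl\varphi+2\int_{\partial\cF}(\alpha-k)(u-u_S)\cdot\varphi+2r_u\int_{\partial\cS}\varphi^\perp\cdot n .
\end{equation}
Indeed $2D(u):D(\varphi)=\curl u\curl\varphi+2\div(\varphi\cdot\nabla u)$. Differentiating $(u-u_S)\cdot n=0$ along the tangent field $\varphi$ gives $(\varphi\cdot\nabla(u-u_S))\cdot n=-k(u-u_S)\cdot\varphi$. This proves \eqref{Dform} for smooth fields, and the general case follows by density.

\begin{Lemma}\label{lem:hardy}
Let $q\in\cU$. If $\chi\in H^1(\cF)$ vanishes on $\partial\cF$, then $\|\chi/\rho\|\lesssim\|\nabla\chi\|$. If moreover $\chi\in H^2(\cF)$, then $w=\nabla^\perp\chi$ satisfies
\[
\|w/\rho\|+\|\rho^{-1/2}w\|_\partial\lesssim\|w\|_1,\qquad \|w\|_4^2+\|w\|_\partial^2+\|\rho^{-1/2}w\|^2\lesssim\|w\|\,\|w\|_1 ,
\]
and, if $h>0$, $\|w\|_1\lesssim\|\curl w\|$.
\end{Lemma}

\begin{proof}
On each vertical segment of $\cG$, the functions $\chi$ and $\partial_1\chi+(g^-)'\partial_2\chi$ vanish at the lower end, and $\partial_2\chi$ has mean zero. Poincar\'e's inequality on these segments gives the bounds for $\chi/\rho$ and $w/\rho$. The other weighted, trace and $L^4$ bounds follow by summing the rescaled local inequalities, in which $\nabla w$ is replaced by $|\nabla w|+|w|/\rho$. Finally, the computation leading to \eqref{Dform} gives $\|\nabla w\|^2=\|\curl w\|^2-\int_{\partial\cF}k|w|^2$, while $\|w\|^2=-\int\chi\curl w\lesssim\|w\|\|\curl w\|$.
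\end{proof}

Let $\vartheta$ be equal to $0$ on $\partial\Omega$, to $1$ on $\partial\cS$ and to $(x_2-g^-)/H$ in $\cG$. Outside $\cG$ we take it uniformly smooth in $(q,x)$. In $\cG$ we have
\begin{equation}\label{theta}
|\partial_1^i\partial_2^j\vartheta|\lesssim\rho^{-\frac i2-j},\qquad\partial_2^2\vartheta=0 .
\end{equation}
Given $\xi\in\R^3$ and $Q\in\R$, let $\psi_S$ be the stream function of the rigid field $\xi$ such that $\psi_S(0,h)=Q$. Let $\tilde\psi_S$ be equal to $\psi_S(x_1,g^+(x_1))$ in $\cG$ and to $\psi_S$ away from $\cG$, the two being joined by a cut-off in $x_1$. With $\nu=\nu_q\cdot\xi$, we have in $\cG$
\[
\tilde\psi_S=Q+\nu x_1+x_1^2s(x_1),
\]
where $s$ is smooth and linear in $\xi$. We denote by $\cL_q(\xi,Q)$ the field equal to $\nabla^\perp(\vartheta\tilde\psi_S)$ in $\cF$ and to the rigid field $\xi$ in $\cS$. By \eqref{theta}, in $\cF$,
\begin{equation}\label{L}
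|\cL_q|\lesssim\frac{|Q|}\rho+\frac{|\nu|}{\rho^{1/2}}+|\xi|,\qquad|\nabla\cL_q|\lesssim\frac{|Q|}{\rho^{3/2}}+\frac{|\nu|}{\rho}+\frac{|\xi|}{\rho^{1/2}} .
\end{equation}

\begin{Lemma}\label{lem:lift}
Let $q\in\cU$ and $u\in\cH_q$, with rigid part $\xi$, flux $Q$ and normal velocity $\nu$.
\begin{enumerate}
\item If $h=0$, then $Q=0$ and $u-\cL_q(\xi,0)$ belongs to the $L^2$ closure of $\nabla^\perp C_c^\infty(\cF)$. In particular $u$ is determined by $\xi$ and by its integrals against $\nabla^\perp C_c^\infty(\cF)$.
\item If $\nV u<\infty$, then $|Q|\lesssim h^{3/4}\nV u$ and $|\nu|\lesssim h^{1/4}\nV u$. Moreover $u=\cL_q(\xi,Q)+w$, where $w$ is as in Lemma \ref{lem:hardy}, and $\|w\|_1+\|u\|_4+\|u\|_\partial\lesssim\nV u$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The mean of $u_1$ on a vertical segment of $\cG$ is $\bar u=-\tilde\psi_S/H$.

If $h=0$, then $\int H\bar u^2dx_1\leq\|u\|^2$ forces $Q=0$. The stream function $\chi$ of $u-\cL_q(\xi,0)$ is in $H^1(\cF)$ and vanishes on $\partial\cF$. Since $\chi/\rho\in L^2$, it can be cut off near the origin with a small error in $H^1$. This proves the first point.

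For the second point, we differentiate $\bar u=\int_0^1u_1(x_1,g^-+\varsigma H)\,d\varsigma$ and get $\int H|\bar u'|^2dx_1\lesssim\|\nabla u\|^2$. Hardy's inequality on each side of the origin gives
\[
\int_{|x_1|<d_0}\bar u^2\lesssim\int_{|x_1|<d_0}x_1^2|\bar u'|^2+\int_{d_0/2<|x_1|<d_0}\bar u^2\lesssim\|u\|_1^2 .
\]
Hence $\int_{-d_0}^{d_0}(Q+\nu x_1)^2(h+x_1^2)^{-2}dx_1\lesssim\nV u^2$. The cross term is odd, so the bounds on $Q$ and $\nu$ follow, also when $h=0$. The rest follows from \eqref{int}, \eqref{L} and Lemma \ref{lem:hardy}.
\end{proof}

\subsection{Harmonic fields}

In the rest of this section $h>0$. We write $f\in\Sy^\beta$ if $|\nabla^jf|\leq C_j\rho^{\beta-j}$ in $\cF$ for all $j\geq0$, with constants independent of $q$.

\begin{Lemma}\label{lem:ell}
Let $\beta\in\{-1,-\frac32\}$ and $f\in\Sy^\beta$. The solution $\chi\in H^1_0(\cF)$ of $\Delta\chi=f$ belongs to $\Sy^{\beta+2}$.
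\end{Lemma}

\begin{proof}
By Lemma \ref{lem:hardy} and \eqref{int}, $\|\nabla\chi\|\lesssim\|\rho f\|\lesssim1$. By local regularity, $\chi$ is bounded in $C^1$ outside $\cG$ and on the two sides $|x_1|=d_0$. In $\cG$ the function $\mathcal B=H^\beta(x_2-g^-)(g^+-x_2)$ satisfies
\[
\Delta\mathcal B=-2H^\beta+O(\rho^{\beta+1})\leq-H^\beta,
\]
because $d_0$ and $h$ are small. The maximum principle gives $|\chi|\lesssim\mathcal B\lesssim\rho^{\beta+2}$. The rescaled Schauder estimates give the bounds on the derivatives.
\end{proof}

Let $\Theta$ be the harmonic function in $\cF$ equal to $0$ on $\partial\Omega$ and to $1$ on $\partial\cS$. We set
\[
Z=\nabla^\perp\Theta,\qquad I=\|Z\|^2,\qquad\lambda=\cD(Z,Z)/I .
\]
For $\xi\in\R^3$, let $\Psi_\xi$ be the harmonic function which vanishes on $\partial\Omega$, equals a stream function of the rigid field $\xi$ on $\partial\cS$, and satisfies $\int_{\partial\cS}\partial_n\Psi_\xi=0$. The Kirchhoff field $K_\xi=\nabla^\perp\Psi_\xi$ has no circulation, so it is a gradient. Extending $Z$ by $0$ and $K_\xi$ by the rigid field, we obtain elements of $\cH_q$, which depend smoothly on $q$ for $h>0$. Every $u\in\cH_q$ has the decomposition, orthogonal in $L^2(\cF)$,
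\begin{equation}\label{dec}
u=K_\xi+\frac\Gamma IZ+w,\qquad\Gamma=\int_\cF u\cdot Z,\qquad w=\nabla^\perp\chi,\quad\chi\in H^1_0(\cF).
\end{equation}
Here $\Delta\chi=\omega:=\curl u$. If $\omega=0$, then $\Gamma$ is, up to the orientation, the circulation around the body.

\begin{Lemma}\label{lem:harm}
For $|\xi|\leq1$ we have $Z\in\Sy^{-1}$, $\nabla Z\in\Sy^{-3/2}$, $K_\xi\in\Sy^{-1/2}$ and $\nabla K_\xi\in\Sy^{-1}$. Moreover
\begin{equation}\label{lambda}
I=\pi\sqrt{\frac2{\kappa h}}\Big(1+O(|q-q_*|^{1/4})\Big),\qquad\lambda=\frac{\kappa+2\alpha+O(|q-q_*|^{1/4})}h,
\end{equation}
and in \eqref{dec} we have $Q(u)=\Gamma/I+O(h^{1/2}|\xi|)$.
\end{Lemma}

\begin{proof}
By \eqref{theta}, $\Delta\vartheta\in\Sy^{-1}$, so $\Theta-\vartheta\in\Sy^1$. This gives the bounds on $Z$, and also $|Z|=1/H+O(1)$ in $\overline\cG$. Therefore
\[
I=\int_{\partial\cS}\partial_n\Theta=\int_{-d_0}^{d_0}\frac{dx_1}H+O(1)=\pi\sqrt{\frac2{\kappa_qh}}+O(|\log h|).
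\]
By \eqref{Dform},
\[
\cD(Z,Z)=2(2\alpha+\kappa_q)\int_{-d_0}^{d_0}\frac{dx_1}{H^2}+O(h^{-1})=(2\alpha+\kappa_q)\,\pi\sqrt{\frac2{\kappa_q}}\,h^{-3/2}+O(h^{-1}).
\]
Since $h+|\kappa_q-\kappa|\lesssim|q-q_*|$, we obtain \eqref{lambda}.

Let $\psi_S\in\Sy^{1/2}$ be the stream function of the rigid field $\xi$ which vanishes at $(0,h)$. Since $\Delta(\Theta\psi_S)\in\Sy^{-1}$, we have $\Psi_\xi=\Theta\psi_S+\chi+c\,\Theta$, where $\chi\in\Sy^1$ vanishes on $\partial\cF$ and $c=\Psi_\xi(0,h)$. The condition $\int\nabla\Psi_\xi\cdot\nabla\Theta=0$ gives
\[
cI=-\int_{\partial\cS}\psi_S\,\partial_n\Theta=-(\nu_q\cdot\xi)\int_{-d_0}^{d_0}\frac{x_1}H\,dx_1+O(1)=O(1),
\]
because $H(x_1)-H(-x_1)=O(|x_1|^3)$. Thus $c=O(h^{1/2})$, and the remaining statements follow.
\end{proof}

\subsection{The equations for the body and for the circulation}

Consider a contact-free weak solution with $q(t)\in\cU$ and $E(u(t))\leq E_0$. From now on the constants may depend on $E_0$. In \eqref{dec} we then have $|\xi|+\|w\|+h^{1/4}|\Gamma|\lesssim1$. We set
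\[
W=\|\omega\|\approx\|w\|_1,\qquad b=W+h^{-1/4}(1+|\Gamma|).
\]
We claim that
\begin{equation}\label{coer}
\nV u+\|u\|_\partial+\|\rho^{-1/2}u\|\lesssim b,\qquad b^2\lesssim\cD(u,u)+h^{-1/2}.
\end{equation}
The first bound follows from Lemmas \ref{lem:hardy} and \ref{lem:harm}. For the second, the form $\cD$ is non-negative and $\cD(K_\xi,K_\xi)\lesssim h^{-1/2}$. Moreover \eqref{Dform} gives $\cD(w,w)=W^2+O(W)$ and $\cD(w,Z)=O(h^{-1/4}W)$, so that
\[
\cD(u-K_\xi,u-K_\xi)=W^2+\lambda\Gamma^2/I+O(W),\qquad\lambda/I\approx h^{-1/2}.
\]

We will use the following identity. If $u$ is divergence free and $\varphi=\nabla^\perp\zeta$, then
\begin{equation}\label{comm}
\partial_t\varphi+u\cdot\nabla\varphi=\nabla^\perp(\partial_t\zeta+u\cdot\nabla\zeta)+\varphi\cdot\nabla u .
\end{equation}
Assume that $u(t)\in\cH_{q(t)}$ has the rigid velocity of the body, and that $\zeta$ is constant in space and time on each component of $\partial\cF$. Then $\partial_t\zeta+u\cdot\nabla\zeta$ and $\varphi\cdot n$ vanish on $\partial\cF$, and \eqref{comm} gives
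\begin{equation}\label{kelvin}
\int_\cF u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)=-\int_\cF\curl u\;(\partial_t\zeta+u\cdot\nabla\zeta).
\end{equation}

We write $\nabla K(u,\tilde u)=(u\cdot\nabla K)\cdot\tilde u$. This form is symmetric when $\curl K=0$. The matrix $M$ defined by $\eta\cdot M\xi=\langle K_\eta,K_\xi\rangle$ is symmetric, bounded and uniformly positive.

\begin{Proposition}\label{pro:ode}
For every $\eta\in\R^3$ we have
\begin{gather}
\eta\cdot M\xi'=P(\eta,\xi)+\int_\cF\nabla K_\eta(u,u)-\cD(u,K_\eta),\label{body}\\
\Gamma'+\lambda\Gamma=f:=\int_\cF\nabla Z(2K_\xi+w,w)-\cD(K_\xi+w,Z).\label{circ}
\end{gather}
Here
\[
P(\eta,\xi)=\int_{\partial\cS}\big(\partial_n\Psi_\eta\;u_S\cdot\nabla\Psi_\xi-K_\eta\cdot K_\xi\;u_S\cdot n\big)+P_0(\eta,\xi),
\]
and $P_0$ is a polynomial with constant coefficients. Moreover
\begin{equation}\label{bounds}
|\xi'|\lesssim h^{-1/2}\Gamma^2+h^{-1/4}b\lesssim b^2,\qquad h''\leq Ch^{-1/4}b,\qquad|f|\lesssim h^{-1}+W^2 .
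\end{equation}
\end{Proposition}

\begin{proof}
We test \eqref{weak} with $K_\eta$, for a fixed $\eta$. The left side is $(\eta\cdot M\xi)'$, and the solid terms on the right give $P_0$. Since $\partial_tK_\eta$ is a gradient, $\int u\cdot\partial_tK_\eta=\int K_\xi\cdot\partial_tK_\eta$. Let $\tilde\eta\in\R^3$ be fixed. The function $\partial_t\Psi_{\tilde\eta}$ vanishes on $\partial\Omega$, and $\partial_t\Psi_{\tilde\eta}+u_S\cdot\nabla\Psi_{\tilde\eta}$ is constant on $\partial\cS$. Hence Reynolds' formula and an integration by parts give
\[
\eta\cdot M'\tilde\eta=\int_\cF K_{\tilde\eta}\cdot\partial_tK_\eta-\int_{\partial\cS}\partial_n\Psi_\eta\;u_S\cdot\nabla\Psi_{\tilde\eta}+\int_{\partial\cS}K_\eta\cdot K_{\tilde\eta}\;u_S\cdot n .
\]
Taking $\tilde\eta=\xi(t)$ at the time $t$ under consideration, we obtain \eqref{body}.

Next we test with $Z$, which gives $\Gamma'=\int u\cdot(\partial_tZ+u\cdot\nabla Z)-\cD(u,Z)$. By \eqref{kelvin}, the integral vanishes when $u$ is replaced by its irrotational part $u-w$. Moreover $\int w\cdot\partial_tZ=0$ because $\partial_t\Theta$ is harmonic, and $\int\nabla Z(w,Z)=\frac12\int w\cdot\nabla|Z|^2=0$. This gives \eqref{circ}.

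By Lemmas \ref{lem:hardy} and \ref{lem:harm} and by \eqref{Dform},
\[
|f|\lesssim\int_\cF\big(\rho^{-2}|w|+\rho^{-3/2}|w|^2\big)+\int_{\partial\cF}\big(\rho^{-3/2}+\rho^{-1}|w|\big)\lesssim h^{-1/4}W+W^2+h^{-1}.
\]

Let $|\eta|=1$. In \eqref{body} we have $|P|\lesssim h^{-1/2}$ and $|\cD(u,K_\eta)|\lesssim h^{-1/4}b$. We expand $\int\nabla K_\eta(u,u)$ by means of \eqref{dec}. The terms which are not quadratic in $\Gamma$ are bounded by a constant times
\[
\int_\cF\frac{|K_\xi|^2+|w|^2}\rho+h^{1/2}|\Gamma|\int_\cF\frac{\rho^{-1/2}+|w|}{\rho^2}\lesssim h^{-1/2}(1+|\Gamma|)+W\lesssim h^{-1/4}b .
\]
For the remaining term we use that $Z$ is tangent and irrotational, and that $K_\eta\cdot n=\nu_q\cdot\eta+O(\rho^{1/2})$ on $\partial\cS$:
\[
\int_\cF\nabla K_\eta(Z,Z)=-\frac12\int_{\partial\cS}|Z|^2K_\eta\cdot n=-\frac{\nu_q\cdot\eta}2\int_{\partial\cS}|Z|^2+O(h^{-1}).
\]
Since $\Gamma^2\lesssim h^{-1/4}|\Gamma|\leq b$, we arrive at
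\[
\xi'=-\frac{\Gamma^2}{2I^2}\Big(\int_{\partial\cS}|Z|^2\Big)M^{-1}\nu_q+O(h^{-1/4}b).
\]
This gives the bound on $\xi'$. The upper bound on $h''$ follows from $h''=\nu_q\cdot\xi'+O(1)$ and $\nu_q\cdot M^{-1}\nu_q>0$.
\end{proof}

The upper bound on $h''$ expresses that the jet can only attract the body to the wall. This sign will decide the critical case $v=v_c$.

\subsection{Comparison of two solutions}

Consider two solutions $(q_1,u_1)$ and $(q_2,u_2)$ as in the previous subsection. The indices $1,2$ now refer to the solutions. We write $h=h(q_1)$, $\cF=\cF_{q_1}$, $b=b_1+b_2$, $W=W_1+W_2$ and
\[
\varepsilon=|q_1-q_2|/h,\qquad\delta\xi=\xi_1-\xi_2,\qquad\delta\Gamma=\Gamma_1-\Gamma_2 .
\]
Let $\mathcal R$ be the rigid motion which takes the position $q_1$ to $q_2$, and set
\[
\Phi(x)=x+\Theta_1(x)(\mathcal Rx-x),\qquad\tilde\omega_2=\det\nabla\Phi\;\omega_2\circ\Phi .
\]
We define $z=\nabla^\perp\zeta$ by $\zeta\in H^1_0(\cF)$ and $\Delta\zeta=\omega_1-\tilde\omega_2$. Finally let
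\[
y=\varepsilon+|\delta\xi|+h^{1/4}|\delta\Gamma|+\|z\| .
\]

\begin{Proposition}\label{pro:stab}
There is $\varepsilon_0>0$ such that, on any time interval where $\varepsilon\leq\varepsilon_0$, the map $\Phi$ is a diffeomorphism of $\cF_{q_1}$ onto $\cF_{q_2}$ with $|\nabla\Phi-\Id|\lesssim\varepsilon$, the function $\|z\|^2$ is locally absolutely continuous, and
\begin{align}
\|u_1-u_2\circ\Phi-z\|&\lesssim\varepsilon+|\delta\xi|+h^{1/4}|\delta\Gamma|,\label{s0}\\
\frac d{dt}\|z\|^2+c\|z\|_1^2&\lesssim b^2y^2\qquad\text{for some }c>0,\label{s1}\\
|\delta\xi'|&\lesssim b^2y+b\big(\|z\|_1+h^{-1/4}|\delta\Gamma|\big),\label{s2}\\
|\delta\Gamma'+\lambda_1\delta\Gamma|&\lesssim h^{-1}(1+|\Gamma_2|)(\varepsilon+|\delta\xi|)+b^2y+b\|z\|_1 .\label{s3}
\end{align}
\end{Proposition}

The proof is given in Section \ref{sec:stab}. We will also use that
\begin{equation}\label{s4}
|(q_1-q_2)'|\lesssim|\delta\xi|+|q_1-q_2| .
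\end{equation}
On a time interval where $h$ is bounded below, these estimates and Young's inequality give
\begin{equation}\label{cont}
X'\leq Cb^2X,\qquad X=|q_1-q_2|^2+|\delta\xi|^2+|\delta\Gamma|^2+\|z\|^2 .
\end{equation}

\section{Limits at a contact time}

In this section $(q,u)$ is a weak solution on $(0,T)$ with bounded energy, such that $q(t)\to q_*$ as $t\to0$. It is not assumed to be contact-free. Both lemmas, with the same proofs, hold on $(-T,0)$.

\begin{Lemma}\label{lem:ball}
Assume that $\int_0^T\cD(u,u)<\infty$. Either $h'(t)$ has the essential limit $0$ as $t\to0$, or the following holds near $0$: the solution is contact-free, $b\in L^2$, $\xi(t)$ has a limit and $h'(t)$ has a non-zero limit.
\end{Lemma}

\begin{proof}
We have $h'=0$ a.e. on $\{h=0\}$. If the first alternative fails, there are $v_0>0$ and $t_n\to0$ with $h(t_n)>0$ and $|h'(t_n)|\geq2v_0$. Where $h>0$, \eqref{coer} and \eqref{bounds} give $|h''|\lesssim\cD(u,u)+h^{-1/2}$. On a subinterval of $(0,T')$ where $h>0$ and $|h'|>v_0$, we have $\int h^{-1/2}dt\leq2v_0^{-1}\sup_{(0,T')}h^{1/2}$. If $T'$ is small, the variation of $h'$ on such an interval is therefore at most $v_0/2$.

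It follows that $|h'|>v_0$ on the whole component of $\{h>0\}\cap(0,T')$ which contains $t_n$. Since $h$ vanishes at the left end of this component, $h'>v_0$ on it, and so its right end is $T'$. Letting $n\to\infty$, we get $h'>v_0$ on $(0,T')$. Then $b^2$ and $\xi'$ are integrable by \eqref{coer} and \eqref{bounds}.
\end{proof}

The next lemma shows that energy does not concentrate at the contact time.

\begin{Lemma}\label{lem:conc}
Assume that $\int_0^T\nV u^2<\infty$. There is a sequence $t_n\to0$ of Lebesgue points of $u$, avoiding any given null set, such that $u(t_n)$ converges in $L^2(\Omega)$ to an element of $\cH_{q_*}$. If moreover the solution is contact-free and $\xi(t)$ has a limit, then $u(t)$ converges in $L^2(\Omega)$ as $t\to0$.
\end{Lemma}

\begin{proof}
We choose $t_n$ such that $t_n\nV{u(t_n)}^2\to0$, $\xi(t_n)$ converges and $u(t_n)\rightharpoonup u^+$ in $L^2(\Omega)$. Clearly $u^+\in\cH_{q_*}$. By Lemma \ref{lem:lift},
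\[
u(t_n)=\cL_{q(t_n)}(0,Q_n)+\cL_{q(t_n)}(\xi(t_n),0)+w_n,\qquad w_n=\nabla^\perp\chi_n .
\]
As $h(t_n)\lesssim t_n$, the square of the $L^2$ norm of the first term is $O(t_n\nV{u(t_n)}^2)$, which tends to $0$. The second term converges pointwise a.e. It also converges in $L^2$, by \eqref{L} and because the integral of $\rho^{-1}$ over $\cF\cap B(0,d)$ is $O(d)$. Hence $w_n\rightharpoonup w$ for some $w$, and we must prove that this convergence is strong.

Let $d_n=\sqrt{t_n}$, so that $d_n\|w_n\|_1\to0$. Let $F_n$ be the set of points of $\cF_{q(t_n)}$ at distance less than $3d_n$ from its boundary. Integrating along the normal segment from the nearest boundary point, and using Lemma \ref{lem:hardy}, we get
\[
d_n^{-2}\|\chi_n\|_{L^2(F_n)}^2\lesssim\|w_n\|_{L^2(F_n)}^2\lesssim d_n\|w_n\|_\partial^2+d_n^2\|\nabla w_n\|^2\longrightarrow0 .
\]
Let $\Xi_n$ be a cut-off equal to $1$ outside $F_n$ and to $0$ within distance $d_n$ of the boundary, with $|\nabla^j\Xi_n|\lesssim d_n^{-j}$. Then $\varphi_n=\nabla^\perp(\Xi_n\chi_n)$ satisfies
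\[
\|\varphi_n-w_n\|+d_n\|\nabla\varphi_n\|\longrightarrow0 .
\]
During $(0,t_n]$ the body moves by $O(t_n)$, so the support of $\varphi_n$ stays at distance at least $d_n/2$ from the boundary of the fluid domain. On this support, Ladyzhenskaya's inequality at scale $d_n$ gives $\|u(t)\|_{L^4}^2\lesssim\nV{u(t)}+d_n^{-1}$. We use the time-independent field $\varphi_n$ in \eqref{weak} between $t_j$ and $t_n$, and we let $j\to\infty$:
\[
\Big|\int_\Omega(u(t_n)-u^+)\cdot\varphi_n\Big|\lesssim\|\nabla\varphi_n\|\int_0^{t_n}\big(\nV u+d_n^{-1}\big)dt\lesssim d_n\|\nabla\varphi_n\|\longrightarrow0 .
\]
Thus $\int(w_n-w)\cdot w_n\to0$, and $w_n\to w$ strongly.

For the last statement, let $\varphi\in\nabla^\perp C_c^\infty(\cF_{q_*})$. By \eqref{weak}, for small $t$,
\begin{equation}\label{lip}
\Big|\frac d{dt}\int_\Omega u\cdot\varphi\Big|\leq C(\varphi,E_0).
\end{equation}
By the first point of Lemma \ref{lem:lift}, $u(t)$ has only one weak cluster point, namely $u^+$. The energy is monotone and converges to $E(u^+)$ along $t_n$. So the convergence is strong.
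\end{proof}

\section{Proof of Theorem \ref{THE:off}}

Note that $v>v_c$ if and only if $\gamma<1/4$. We set
\[
\sigma=\gamma\ \text{ if }\gamma<\tfrac14,\qquad\sigma=\tfrac18\ \text{ if }\gamma\geq\tfrac14,\qquad\mu=\tfrac14-\sigma .
\]
Then $0<\sigma\leq\gamma$ and $0<\mu<1/4$. Let $\xi_*$ be the rigid part of $u_*$.

\subsection{Behaviour of an arbitrary solution}

Let $(q,u)$ be issued from $(q_*,u_*)$. Then $\xi(t)\to\xi_*$, $|q-q_*|\lesssim t$ and $h\sim vt$. By \eqref{energy} and \eqref{coer}, $b\in L^2(0,T)$ for small $T$. We prove that there is $A\in\R$, with $A=0$ if $\gamma\geq1/4$, such that for $0<s<t\leq T$
\begin{equation}\label{asym}
\lim_{t\to0}t^\gamma\Gamma(t)=A,\qquad|\Gamma(t)|\lesssim t^{-\sigma},\qquad\exp\Big(-\int_s^t\lambda\Big)\lesssim(s/t)^\gamma .
\end{equation}

Integrating the upper bound on $h''$ in \eqref{bounds}, we get $h'\leq v+Ct^{1/4}$. By \eqref{lambda} this implies $\lambda\geq\gamma/t-Ct^{-3/4}$, which proves the last estimate in \eqref{asym}.

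\emph{The case $\gamma\geq1/4$.} Since $\int t^{-1/2}\Gamma^2dt<\infty$, there is a sequence $s_n\to0$ with $s_n^{1/4}\Gamma(s_n)\to0$. We integrate \eqref{circ} from $s_n$ to $t$ and let $n\to\infty$:
\[
|\Gamma(t)|\lesssim\int_0^t(s/t)^\gamma\big(s^{-1}+W^2\big)ds\lesssim1 .
\]

\emph{The case $\gamma<1/4$.} Choose $\gamma'\in(\gamma,1/4)$. For small $t$ we have $\lambda\leq\gamma'/t$, so integrating \eqref{circ} backwards gives $|\Gamma|\lesssim t^{-\gamma'}$. By \eqref{bounds}, $|\xi-\xi_*|\lesssim t^{1/2-2\gamma'}+t^{1/4}$. Hence $h/(vt)-1$ is bounded by a positive power of $t$, and $\lambda-\gamma/t$ is integrable. The function $\Lambda(t)=t^\gamma\exp\int_0^t(\lambda-\gamma/s)\,ds$ satisfies $(\Lambda\Gamma)'=\Lambda f$ and $\int_0^t\Lambda|f|\lesssim t^\gamma$. Thus $\Lambda\Gamma=A+O(t^\gamma)$ for some $A$, and \eqref{asym} is proved.

In both cases \eqref{bounds} and \eqref{asym} give
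\begin{equation}\label{rate}
|\xi(t)-\xi_*|\lesssim t^{2\mu}+t^{1/4}.
\end{equation}
By Lemma \ref{lem:harm},
\[
t^{\gamma-\frac12}Q(u(t))\longrightarrow\frac A\pi\sqrt{\frac{\kappa v}2}\, .
\]
It remains to prove that each admissible value of $A$ corresponds to exactly one solution.

\subsection{Uniqueness}

Consider two solutions with the same $A$. By \eqref{rate}, \eqref{s4} and \eqref{asym}, the quantity
\[
Y=\sup_{0<t\leq T}t^{-\mu}\big(\varepsilon+|\delta\xi|+t^{1/4}|\delta\Gamma|\big)
\]
is finite. In particular Proposition \ref{pro:stab} applies if $T$ is small. Let
\[
B=b+t^{-\frac14-\sigma},\qquad\beta_T=\int_0^TB^2dt .
\]
As $\sigma<1/4$, we have $\beta_T\to0$ when $T\to0$. The constants below do not depend on $T$.

As $t\to0$, both solutions tend to $u_*$ in $L^2(\Omega)$, and $\Phi$ tends uniformly to the identity with Jacobian tending to $1$. Hence $\|u_1-u_2\circ\Phi\|\to0$, and $\|z\|\to0$ by \eqref{s0}. Gr\"onwall's lemma in \eqref{s1} gives
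\[
\|z(t)\|^2+\int_0^t\|z\|_1^2\lesssim\beta_T\,t^{2\mu}Y^2 .
\]
In particular $y\lesssim t^\mu Y$. Since the two solutions have the same $A$, we have $s^\gamma\delta\Gamma(s)\to0$ as $s\to0$. We can thus integrate \eqref{s3} from $0$. Using \eqref{asym} and $\gamma-\sigma+\mu>0$, we find
\[
|\delta\Gamma(t)|\lesssim\int_0^t(s/t)^\gamma\big(s^{\mu-\sigma-1}Y+B^2s^\mu Y+B\|z\|_1\big)ds\lesssim t^{\mu-\sigma}Y .
\]
It follows that $t^{1/4}|\delta\Gamma|\lesssim t^{2\mu}Y$ and $h^{-1/4}|\delta\Gamma|\lesssim Bt^\mu Y$. Then \eqref{s2} and \eqref{s4} give
\[
|\delta\xi(t)|\lesssim\beta_T\,t^\mu Y,\qquad\varepsilon(t)\lesssim\frac1t\int_0^t|\delta\xi|\lesssim\beta_T\,t^\mu Y .
\]
Altogether $Y\leq C(\beta_T+T^\mu)Y$. For small $T$ we get $Y=0$, then $z=0$, and the two solutions coincide.

\subsection{Existence}

Fix $A\in\R$, with $A=0$ if $\gamma\geq1/4$, and a sequence $t_n\downarrow0$. Let $(q_n,u_n)$ be the solution given by Theorem \ref{THE:known} with the following data at time $t_n$. The position is obtained by translating $q_*$ by $vt_n$ along the common normal. The velocity is
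\[
u_n(t_n)=K_{\xi_*}+\frac{At_n^{-\gamma}}IZ+w_n,
\]
where $w_n$ is the orthogonal projection of $u_*$ on $\nabla^\perp H^1_0(\cF_{q_n(t_n)})$. The energy of the second term is $O(A^2t_n^{1/2-2\gamma})$, so the energies are bounded. At time $t_n$ we have $h=vt_n$ and $h'=v$.

Let $T$ be small, and consider the largest subinterval of $[t_n,T]$ starting at $t_n$ on which $q_n\in\cU$ and $|h'-v|\leq t^\mu$. There, with constants independent of $n$ and $T$,
\[
|q_n-q_*|\lesssim t,\qquad h=vt(1+O(t^\mu)),\qquad\lambda=\gamma/t+O(t^{\mu-1}),\qquad\int b^2dt\lesssim1 .
\]
Integrating \eqref{circ} from $t_n$, we obtain
\begin{equation}\label{Gn}
t^\gamma\Gamma_n(t)=A+O(|A|t^\mu+t^\gamma).
\end{equation}
Hence $|\Gamma_n|\lesssim t^{-\sigma}$, and \eqref{bounds} shows that $\xi_n$ satisfies \eqref{rate}. Therefore $|h'-v|\leq C(t^{2\mu}+t^{1/4})\leq\frac12t^\mu$ if $T$ is small. So all these estimates hold on the whole of $[t_n,T]$, with $T$ independent of $n$.

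Along a subsequence, $q_n\to q$ locally uniformly on $(0,T]$. By Fatou's lemma, $\liminf_nW_n(s)<\infty$ for a.e. $s$. Take such an $s$. Along a further subsequence, $\xi_n(s)$ and $\Gamma_n(s)$ converge, and the vorticities $\omega_n(s)$, pulled back to $\cF_{q(s)}$ as in Proposition \ref{pro:stab}, converge weakly in $L^2$ and hence strongly in $H^{-1}$. Through \eqref{dec} these limits define an element of $\cH_{q(s)}$. We compare $(q_n,u_n)$ with the solution which has this datum at time $s$. The quantity $X$ in \eqref{cont} tends to $0$ at time $s$, hence uniformly as long as the latter solution stays close to $q$. By continuation, this solution exists up to time $T$, its position is $q$, and by \eqref{s0} its velocity is the limit of $u_n(t)$ in $L^2(\Omega)$.

A diagonal argument with $s\to0$ now gives a contact-free weak solution $(q,u)$ on $(0,T)$. It has bounded energy and satisfies $|q-q_*|\lesssim t$, $h\approx t$, \eqref{rate} and \eqref{Gn}. By \eqref{energy} and \eqref{coer}, $\nV u\in L^2(0,T)$. By Lemma \ref{lem:conc}, $u(t)$ converges in $L^2(\Omega)$ as $t\to0$ to some $u^+\in\cH_{q_*}$, whose rigid part is $\xi_*$.

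Finally let $\varphi\in\nabla^\perp C_c^\infty(\cF_{q_*})$. For large $n$ we have $\int u_n(t_n)\cdot\varphi=\int u_*\cdot\varphi$, so \eqref{lip} gives $\int u^+\cdot\varphi=\int u_*\cdot\varphi$. By Lemma \ref{lem:lift}, $u^+=u_*$. Thus $(q,u)$ is issued from $(q_*,u_*)$, and $t^\gamma\Gamma\to A$ by \eqref{Gn}. \qed

\section{Proof of Theorem \ref{THE:col}}

Let $h_0=h(q_0)$. Consider the largest interval $[0,t_*)$ on which $q\in\cU$, $h>0$ and $h'<-v$. Then $t_*\leq h_0/v$ and $\int_0^{t_*}h^{-1/2}dt\leq2h_0^{1/2}/v$. By \eqref{energy} and \eqref{coer}, $\int_0^{t_*}b^2\lesssim1$. By \eqref{bounds} and the Cauchy--Schwarz inequality,
\[
h'(t)\leq-2v+Ch_0^{1/4},\qquad|q(t)-q_0|\leq Ch_0,
\]
where $C$ depends on $v$ and $E_0$. If $q_0$ is close enough to $q_*$, the interval can only end because $h(t_*)=0$, and $q(t_*)$ is then a simple contact. Since $|\xi'|\lesssim b^2$ is integrable, $h'$ has a limit. \qed

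\medskip
The smooth data $u_0=K_\xi$, with $\xi=-3v\nu_{q_0}/|\nu_{q_0}|^2$, have normal velocity $-3v$ and energy less than $Cv^2$, where $C$ does not depend on $v$ or $q_0$. We apply the theorem with $E_0=Cv^2$. For all data near these, the impact speed lies between $v$ and $C'v$. Taking $v$ small or large proves the last statement of the Corollary. The other statements are contained in Theorem \ref{THE:reb}.

\section{Proof of Theorem \ref{THE:reb}}

By \eqref{energy}, Lemma \ref{lem:ball}, \eqref{coer} and Lemma \ref{lem:conc}, $\nV u$ is square integrable up to $t_*$, and $u(t)$ has a strong limit $u^-$. It satisfies $\nu(u^-)=-v$ and $E(u^-)+\int_0^{t_*}\cD(u,u)=E(u_0)$. The form $\nu$ does not vanish on $\cH_{q_*}$, so $m_*$ is well defined, and
\begin{equation}\label{ue}
\nu(u^e)=ev,\qquad E(u^e)=E(u^-)-\tfrac12(1-e^2)m_*v^2 .
\end{equation}

\emph{Construction of continuations.} Let $e\in(0,1]$. We extend $(q,u)$ after $t_*$ by any solution issued from $(q_*,u^e)$. Then $\nV u$ is square integrable across $t_*$. By \eqref{ue}, \eqref{ineq} holds, with equality if $e=1$. Let $\varphi$ be a test function. The right side of \eqref{weak} is integrable across $t_*$ by Lemma \ref{lem:lift}, and \eqref{weak} holds on both sides of $t_*$. The jump of $\langle u,\varphi\rangle$ at $t_*$ is
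\[
\langle u^e-u^-,\varphi(t_*)\rangle=(1+e)m_*v\;\nu(\varphi(t_*)).
\]
It vanishes, because $|\nu(\varphi(t))|\lesssim h(t)^{1/4}\nV{\varphi(t)}$ by Lemma \ref{lem:lift}. So \eqref{weak} holds across $t_*$, and we have a continuation with coefficient $e$.

\emph{Classification.} Let $(q,u)$ be any continuation. By Lemma \ref{lem:ball}, $h'$ has an essential limit as $t\downarrow t_*$. It is non-negative since $h\geq0$, and we write it as $ev$. By Lemma \ref{lem:conc}, $u(t_n)\to u^+$ strongly for a sequence $t_n\downarrow t_*$, and we may assume that $\nu(u^+)=ev$. We claim that
\begin{equation}\label{jump}
\langle u^+-u^-,\varphi_*\rangle=0\qquad\text{for all }\varphi_*\in\cH_{q_*}\text{ with }\nu(\varphi_*)=0 .
\end{equation}
For $\varphi_*\in\nabla^\perp C_c^\infty(\cF_{q_*})$ this follows from \eqref{lip}. By Lemma \ref{lem:lift}, it remains to treat $\varphi_*=\cL_{q_*}(\eta_*,0)$ for $\eta_*$ in a basis of the plane $\nu_{q_*}\cdot\eta_*=0$.

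We choose a smooth function $\eta(q)$ with $\eta(q_*)=\eta_*$ and $\nu_q\cdot\eta(q)=0$, and we set $\varphi(t)=\cL_{q(t)}(\eta(q(t)),0)$. By \eqref{L}, $|\varphi|\lesssim1$ and $|\nabla\varphi|\lesssim\rho^{-1/2}$. In $\cG$ the stream function of $\varphi$ is $x_1^2s(x_1)(x_2-g^-)/H$, and we have $\partial_tg^-=O(x_1^2)$ and $\partial_tH=h'+O(x_1^2)$. The motion of the coordinates contributes $O(|\varphi|+|\nabla\varphi|)$ to $\partial_t\varphi$. Hence $|\partial_t\varphi|\lesssim\rho^{-1/2}+|h'|/\rho$. By \eqref{int} and Lemma \ref{lem:lift},
\[
\|\partial_t\varphi\|\lesssim1+\nV u\qquad\text{for a.e. }t,
\]
where we use that $h'=0$ a.e. on $\{h=0\}$. So $\varphi$ is a test function near $t_*$, and $\langle u,\varphi\rangle$ agrees a.e. with a continuous function. Choosing the $t_n$ outside the exceptional sets, we obtain \eqref{jump}.

By \eqref{jump}, $u^+-u^-$ is a multiple of $N$, so $u^+=u^e$. We may also assume that \eqref{ineq} holds at the times $t_n$. In the limit it gives $E(u^e)\leq E(u^-)$, that is $e\leq1$. If equality holds in \eqref{ineq} near $t_*$, the same limit gives $e=1$. Finally, if $e>0$, then by Lemma \ref{lem:ball} the solution is contact-free just after $t_*$ and $\xi$ has a limit. By Lemma \ref{lem:conc}, $u(t)\to u^e$ strongly. The continuation is thus a solution issued from $(q_*,u^e)$, and Theorem \ref{THE:off} applies. \qed

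\section{Proof of Proposition \ref{pro:stab}}\label{sec:stab}

\subsection{Change of variables}

The affine field $\mathcal Rx-x$ has coefficients $O(\varepsilon h)$. By Lemma \ref{lem:harm},
\begin{equation}\label{Phi}
\nabla\Phi-\Id\in\varepsilon h\,\Sy^{-1}\subset\varepsilon\,\Sy^0,\qquad\nabla^2\Phi\in\varepsilon\,\Sy^{-1/2}.
\end{equation}
The map $\Phi$ is the identity on $\partial\Omega$ and equals $\mathcal R$ on $\partial\cS_{q_1}$. For small $\varepsilon_0$ its Jacobian is positive, so by a degree argument it is a diffeomorphism of $\cF_{q_1}$ onto $\cF_{q_2}$. On the boundary it preserves length and curvature, and it turns the normal by $O(\varepsilon h)$. We also have $h(q_2)\approx h$ and $\rho_2\circ\Phi\approx\rho$.

The function $\partial_t\Theta_1$ is harmonic. It vanishes on $\partial\Omega$ and equals $-u_{1,S}\cdot\nabla\Theta_1$ on $\partial\cS$, so $|\partial_t\Theta_1|\lesssim1/h$. Since $|\partial_t\mathcal Rx|\lesssim|\delta\xi|$, we get
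\begin{equation}\label{Phit}
|\partial_t\Phi|\lesssim\varepsilon+|\delta\xi| .
\end{equation}

For a field $U$ attached to the solutions we write $\delta U=U_1-U_2\circ\Phi$. For instance $\delta\nabla u=\nabla u_1-(\nabla u_2)\circ\Phi$. For a function $F$ on $\cF_{q_2}$, \eqref{Phi} gives
\begin{equation}\label{chain}
\begin{aligned}
|\nabla(F\circ\Phi)-(\nabla F)\circ\Phi|&\lesssim\varepsilon|\nabla F|\circ\Phi,\\
|\nabla^2(F\circ\Phi)-(\nabla^2F)\circ\Phi|&\lesssim\varepsilon|\nabla^2F|\circ\Phi+\varepsilon\rho^{-1/2}|\nabla F|\circ\Phi .
\end{aligned}
\end{equation}
The Dirichlet form on $\cF_{q_2}$ is transformed into $\int_\cF\mathbb A\nabla\,\cdot\,\nabla$, where $|\mathbb A-\Id|\lesssim\varepsilon h/\rho$.

\subsection{Differences of the components}

By the chain rule, \eqref{Phi} and Lemma \ref{lem:harm}, we have $\Delta(\Theta_2\circ\Phi)\in\varepsilon\Sy^{-3/2}$. As $\delta\Theta$ vanishes on $\partial\cF$, Lemma \ref{lem:ell} gives $\delta\Theta\in\varepsilon\Sy^{1/2}$.

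Fix $\eta$ with $|\eta|\leq1$. In the same way $\Delta(\Psi_{\eta,2}\circ\Phi)\in\varepsilon\Sy^{-1}$. Since $\eta$ is given in the frame of the body, $\delta\Psi_\eta$ is equal to a constant $c$ on $\partial\cS$. Hence $\delta\Psi_\eta-c\,\Theta_1\in\varepsilon\Sy^1$. The two conditions of zero circulation read $\int\nabla\Psi_{\eta,1}\cdot\nabla\Theta_1=0$ and $\int\mathbb A\nabla(\Psi_{\eta,2}\circ\Phi)\cdot\nabla\Theta_1=0$. Therefore
\[
|c|\,I=\Big|\int_\cF(\mathbb A-\Id)\nabla(\Psi_{\eta,2}\circ\Phi)\cdot\nabla\Theta_1\Big|\lesssim\varepsilon h\int_\cF\rho^{-5/2}\lesssim\varepsilon,
\]
that is $|c|\lesssim\varepsilon h^{1/2}$. With \eqref{chain} we conclude that
\begin{equation}\label{dK}
\rho|\delta Z|+\rho^{3/2}|\delta\nabla Z|+\rho^{1/2}|\delta K_\eta|+\rho|\delta\nabla K_\eta|\lesssim\varepsilon .
\end{equation}
Thus each harmonic field changes by at most $\varepsilon$ times its bound in Lemma \ref{lem:harm}. By \eqref{int} and \eqref{Dform},
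\begin{equation}\label{dM}
|\delta M|\lesssim\varepsilon,\qquad|\delta I|\lesssim\varepsilon I,\qquad|\delta\lambda|\lesssim\varepsilon/h .
\end{equation}
The irrotational parts $u^{\rm irr}=K_\xi+\Gamma Z/I$ then satisfy
\begin{equation}\label{dirr}
|\delta u^{\rm irr}|+\rho^{1/2}|\delta\nabla u^{\rm irr}|\lesssim\frac{\varepsilon+|\delta\xi|}{\rho^{1/2}}+\frac{h^{1/2}(|\delta\Gamma|+\varepsilon|\Gamma_2|)}\rho .
\end{equation}

For the rotational parts we write $\delta\chi=\zeta+\zeta^\sharp$, where $\zeta^\sharp\in H^1_0(\cF)$ solves
\[
\Delta\zeta^\sharp=\tilde\omega_2-\Delta(\chi_2\circ\Phi)=\div\big((\mathbb A-\Id)\nabla(\chi_2\circ\Phi)\big).
\]
The second expression gives $\|\nabla\zeta^\sharp\|\lesssim\varepsilon$. The first one, with \eqref{chain} and Lemma \ref{lem:hardy}, gives $\|\nabla\zeta^\sharp\|_1\lesssim\varepsilon W$. By \eqref{chain} and Lemma \ref{lem:hardy} again, the error $w^\sharp=\delta w-z$ satisfies
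\begin{equation}\label{dw}
\begin{gathered}
\|w^\sharp\|\lesssim\varepsilon,\qquad\|w^\sharp\|_4^2\lesssim\varepsilon^2W,\\
\|w^\sharp/\rho\|+\|\rho^{-1/2}w^\sharp\|_\partial+\|\delta\nabla w-\nabla z\|\lesssim\varepsilon W .
\end{gathered}
\end{equation}
Estimate \eqref{s0} follows from \eqref{dirr} and \eqref{dw}. So does
\begin{equation}\label{du}
\|\delta\nabla u\|+\|\delta u\|_\partial+\|\rho^{-1/2}\delta u\|\lesssim\|z\|_1+h^{-1/4}|\delta\Gamma|+by .
\end{equation}

\subsection{The body and the circulation}

We subtract the two equations \eqref{body}, after transporting the integrals by $\Phi$. We have $|\delta M\,\xi_2'|\lesssim\varepsilon b^2$ and $|\delta P|\lesssim h^{-1/2}y$. The other two terms satisfy
\[
\Big|\int_\cF\nabla K_\eta(u,u)\Big|\lesssim\|\rho^{-1/2}u\|^2,\qquad|\cD(u,K_\eta)|\lesssim h^{-1/4}(\nV u+\|u\|_\partial),
\]
and they are multilinear. By \eqref{coer}, \eqref{dK} and \eqref{du}, their differences are bounded by a constant times $b(\|z\|_1+h^{-1/4}|\delta\Gamma|+by)$. This proves \eqref{s2}.

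From \eqref{circ} we get $\delta\Gamma'+\lambda_1\delta\Gamma=\delta f-\Gamma_2\,\delta\lambda$, and the last term is $O(\varepsilon|\Gamma_2|/h)$. By \eqref{Dform} and \eqref{dK}, the difference of the terms $\cD(K_\xi,Z)$ is $O((\varepsilon+|\delta\xi|)/h)$. The rest of $f$ is multilinear and is bounded by a constant times
\[
\|\rho^{-1/2}(2K_\xi+w)\|\,\|w/\rho\|+h^{-1/4}\|\rho^{-1/2}w\|_\partial .
\]
By \eqref{dK} and \eqref{dw}, its difference is $O(b\|z\|_1+b^2y)$. This proves \eqref{s3}.

\subsection{The vorticity}

We work on a compact time interval, where the solutions stay at positive distance from the wall. For a given solution, let $\mathcal Z$ be the space of functions $\zeta\in L^2_tH^2_x$ with $\partial_t\zeta\in L^2_tL^2_x$ which vanish on $\partial\cF$. Such functions satisfy $\nabla\zeta\in C^0_tL^2_x\cap L^4_{t,x}$. We claim that for all $\zeta\in\mathcal Z$, with $z=\nabla^\perp\zeta$,
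\begin{gather}
\frac d{dt}\int_\cF\omega\zeta=\int_\cF\omega(\partial_t\zeta+u\cdot\nabla\zeta)+\cD(u,z),\label{vort}\\
\int_\cF\Delta\zeta\,(\partial_t\zeta+u\cdot\nabla\zeta)=-\frac12\frac d{dt}\|z\|^2+\int_\cF(z\cdot\nabla u)\cdot z .\label{chainrule}
\end{gather}
If $\zeta$ is $C^1$ in time and smooth in space, \eqref{vort} follows from \eqref{weak} and \eqref{kelvin}, and \eqref{chainrule} follows from \eqref{comm} and Reynolds' formula. The general case follows by density, since $u\in L^4_{t,x}$.

The function $\zeta$ of Proposition \ref{pro:stab} belongs to the space $\mathcal Z$ of the first solution. To see this, we fix the domain by diffeomorphisms which are $C^1$ in time and smooth in space, and we let $V_0=H^2\cap H^1_0$ on the fixed domain. We use \eqref{weak} with test functions whose transported stream function is a fixed element of $V_0$. This shows that the transported densities $\omega_1$ and $\tilde\omega_2$ belong to $L^2_tL^2_x\cap H^1_tV_0'$. The transported Laplacian is an isomorphism from $V_0$ to $L^2$ and, by transposition, from $L^2$ to $V_0'$, and it is $C^1$ in time. Hence $\zeta\in\mathcal Z$. Likewise $\zeta\circ\Phi^{-1}$ belongs to the space $\mathcal Z$ of the second solution.

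We apply \eqref{vort} to $u_1$ with $\zeta$, and to $u_2$ with $\zeta\circ\Phi^{-1}$. Set
\[
\tilde z=\nabla^\perp(\zeta\circ\Phi^{-1}),\qquad\tilde u=(\nabla\Phi)^{-1}(u_2\circ\Phi-\partial_t\Phi).
\]
Subtracting, and using \eqref{chainrule} and $\int(\omega_1-\tilde\omega_2)\zeta=-\|z\|^2$, we obtain
\begin{equation}\label{zen}
\frac12\frac d{dt}\|z\|^2+\cD(u_1,z)-\cD(u_2,\tilde z)=-\int_\cF(z\cdot\nabla u_1)\cdot z-\int_\cF\tilde\omega_2\,(u_1-\tilde u)\cdot\nabla\zeta .
\end{equation}

By \eqref{Dform} and \eqref{chain}, the difference of the viscous terms is equal to $\|\curl z\|^2$, up to an error bounded by a constant times
\[
\varepsilon W\|z\|_1+\int_{\partial\cF}\big(|\delta u|+\varepsilon|u_2\circ\Phi|+y\big)|z| .
\]
By \eqref{dirr} and $h^{1/4}|\Gamma_2|\lesssim1$, we have
\[
\|\rho^{1/2}\delta u^{\rm irr}\|_\partial+\varepsilon\|\rho^{1/2}u_2^{\rm irr}\circ\Phi\|_\partial\lesssim y .
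\]
With \eqref{dw} and Lemma \ref{lem:hardy}, the error is thus at most $C(y+\varepsilon W+\|z\|)\|z\|_1\lesssim by\|z\|_1$.

The first term on the right side of \eqref{zen} is bounded by $\|\nabla u_1\|\|z\|_4^2\lesssim by\|z\|_1$. For the last term, \eqref{Phi}, \eqref{Phit} and \eqref{dirr} give
\[
|u_1-\tilde u|\lesssim|z|+|w^\sharp|+\varepsilon|w_2\circ\Phi|+y/\rho .
\]
By \eqref{dw} and Lemma \ref{lem:hardy},
\[
\big\|\,|u_1-\tilde u|\,|z|\,\big\|\lesssim\|z\|_4^2+\varepsilon^2W+y\|z/\rho\|\lesssim y\|z\|_1+y^2W .
\]
So the last term of \eqref{zen} is $O(by\|z\|_1+b^2y^2)$. Since $\|z\|_1\lesssim\|\curl z\|$, Young's inequality gives \eqref{s1}. \qed

\end{document}
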